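\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
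\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}

\title{An invariance principle and universal exponents for superdiffusive $2d$ ``true'' self-avoiding walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the continuous-time ``true'' self-avoiding walk on $\Z^2$ in its stationary regime, at a fixed and arbitrary strength of the self-repulsion. The jump rates belong to a large class which contains the exponential weights of Amit, Parisi and Peliti, and the equilibrium of the local time is in general not Gaussian.

Our main result is a superdiffusive invariance principle for the anisotropic walk, which is repelled in one coordinate direction. The variance of that coordinate is asymptotic to $\varsigma^2t(\log t)^{2/3}$, with $\varsigma$ explicit, and the rescaled path converges to a Brownian motion. For the isotropic walk we prove that the mean-square displacement is $t(\log t)^{1/2}$ up to powers of $\log\log t$. Both exponents predicted by T\'oth and Valk\'o are therefore universal in this class. The proofs use no chaos decomposition.
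\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction and related works}

The ``true'' self-avoiding walk (TSAW) is a nearest-neighbour walk which favours the sites where it has spent less time. It was introduced by Amit, Parisi and Peliti \cite{APP}, who found that its critical dimension is $2$. Its continuous relative is the self-repelling Brownian polymer (SRBP) of \cite{NRW,DR}. In dimension $1$ the displacement is expected to be of order $t^{2/3}$, and for special models this is known, together with the limit \cite{Toth,TW}. In dimension $d\ge3$, Horv\'ath, T\'oth and Vet\H o \cite{HTV} found a stationary law for the local time seen from the walker. They proved diffusive bounds, and a central limit theorem for certain rates for which this law is Gaussian.

In dimension $2$ one expects a logarithmic correction,
\begin{equation}\label{e:conj}
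\bE|X_t|^2\approx t(\log t)^{\gamma},
\end{equation}
and a Gaussian limit. Physicists proposed different values of $\gamma$ \cite{APP,OP}. T\'oth and Valk\'o \cite{TV} (see also \cite[Section 1.1]{HTV}) predicted $\gamma=1/2$ for the isotropic model, and $\gamma=2/3$ for the anisotropic one, in which the repulsion acts on one coordinate only. For the SRBP, and in the sense of Laplace transforms, they proved the upper bound $t\log t$ and the respective lower bounds $t\log\log t$ and $t(\log t)^{1/2}$.

Cannizzaro and Giles \cite{CG} obtained an invariance principle for the isotropic SRBP with a coupling constant that vanishes as the scale grows. Their limiting diffusivity supports $\gamma=1/2$, and they expected the power $2/3$ in the anisotropic case. The scaling limit of the anisotropic polymer at fixed coupling is listed as an open problem in \cite[Section 1.2]{CMT}.

More is known about other critical systems. For a diffusion in the curl of the Gaussian free field, the exponent was found in \cite{CHT,CMOW} and the invariance principle in \cite{ABK}. For the asymmetric exclusion process the exponent is due to Yau \cite{Yau}. Superdiffusive central limit theorems for Burgers-type equations were proved in \cite{CMT,CKM}. In these works the environment is frozen, or else the invariant measure has a chaos decomposition. The TSAW has neither feature, since it rewrites its environment and its equilibrium is an anharmonic gradient Gibbs measure.

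We prove \eqref{e:conj} with both predicted exponents for the TSAW at fixed coupling. In the anisotropic case we also obtain the exact asymptotics and the invariance principle.

\subsection{The model and main results}

The following assumption is in force throughout.

\begin{assumption}\label{a:w}
The rate function $w\colon\R\to(0,\infty)$ is smooth. With $V(u)=\int_0^u(w(v)-w(-v))\dd v$, there is $C<\infty$ such that
\[
V''\ge 1/C,\qquad V(u)\le Ce^{C|u|},\qquad |w^{(j)}|\le C(1+V)^C\quad(0\le j\le3).
\]
\end{assumption}

The main example is $w(u)=e^{\beta u}$ with any $\beta>0$. This is the continuous-time form of the walk of \cite{APP}, and $V(u)=\frac2\beta(\cosh\beta u-1)$.

The set of \emph{active} directions is $I=\{1\}$ in the \emph{anisotropic} case and $I=\{1,2\}$ in the \emph{isotropic} case. Let $X_0=0$ and $\phi_t(x)=\phi_0(x)+\int_0^t\mathbf 1_{X_s=x}\dd s$. The walk jumps from $x$ to $x+e$ at rate
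\[
c_e=\begin{cases}w\big(\phi_t(x)-\phi_t(x+e)\big),&e=\pm e_i,\ i\in I,\\ 1,&e=\pm e_i,\ i\notin I.\end{cases}
\]
Only the slopes $\eta_t(x,i)=\phi_t(x+e_i)-\phi_t(x)$, $i\in I$, matter. As in \cite{HTV,TV,CG}, we draw $\eta_0$ from the stationary law $\PP$. In the anisotropic case this means that the $\eta_0(x,1)$ are independent, with density proportional to $e^{-V}$ and variance
\[
\mathfrak v=\int u^2e^{-V(u)}\dd u\Big/\int e^{-V(u)}\dd u .
\]
In the isotropic case $\PP$ is the gradient Gibbs measure with potential $V$ and zero tilt, that is, any weak limit point of the periodic measures defined below. The annealed law is denoted by $\bP$.

\begin{theorem}\label{t:aniso}
Consider the anisotropic TSAW and set $\varsigma^2=\frac12\big(\frac{3}{\pi\mathfrak v}\big)^{2/3}$. As $t\to\infty$,
\[
\bE\big[(X^1_t)^2\big]=(1+o(1))\,\varsigma^2\,t(\log t)^{2/3}.
\]
Moreover, the conditional law given $\eta_0$ of
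\[
\Big(\frac{X^1_{st}}{\varsigma\,t^{1/2}(\log t)^{1/3}},\ \frac{X^2_{st}}{(2t)^{1/2}}\Big)_{s\in[0,1]}
\]
converges weakly on Skorokhod space, in $\PP$-probability, to the law of a standard planar Brownian motion. In particular the convergence holds under $\bP$.
\end{theorem}

The constant involves $1/\mathfrak v$, and not the variance $\E[V'(\eta)^2]$ of the microscopic drift. By the Cram\'er--Rao inequality the latter is strictly larger unless $V$ is quadratic. The drift thus has a white-noise component of order one which does not contribute to $\varsigma$, because the walk erases it.

\begin{theorem}\label{t:iso}
For the isotropic TSAW there is $C<\infty$ such that, for all large $t$,
\[
\frac{t\sqrt{\log t}}{(\log\log t)^{C}}\le \bE|X_t|^2\le\bE\sup_{s\le t}|X_s|^2\le t\sqrt{\log t}\,(\log\log t)^C .
\]
Moreover, for all $r\ge\sqrt t$,
\[
\bP\Big(\sup_{s\le t}|X_s|\le r\Big)\le \frac{r^2(\log\log t)^C}{t\sqrt{\log t}} .
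\]
In particular, $\sup_{s\le t}|X_s|=t^{1/2}(\log t)^{1/4+o(1)}$ in probability.
\end{theorem}

We do not obtain the exact asymptotics or the scaling limit of the isotropic walk. Nor do we treat the initial condition $\phi_0=0$.

Both theorems come from a single construction, in two stages. The first replaces the drift $-V'(\eta)$ by a multiple of the locally averaged slope, with an algebraic error. This is a fluctuation--dissipation relation in the spirit of \cite{LY}, and the required corrector turns out to be that of the Helffer--Sj\"ostrand equation of the Gibbs measure \cite{NS}. To estimate it we use the dyadic block argument of Gon\c calves and Jara \cite{GJ} in the anisotropic case. In the isotropic case we use the idea of Armstrong and Dario \cite{AD} of comparing Langevin dynamics at nearby tilts.

The second stage removes the averaged slope one range of scales at a time. This is inspired by the scale-by-scale homogenisation of \cite{CMOW}. As in the variational principles of \cite{FP}, we carry along a flux as well as a gradient. The new difficulty is that the self-interaction does not preserve divergence form, so that a small error may act as a drift on all later scales. This is related to the ``nuisance region'' of \cite{CG}. We overcome it through reflection symmetry and a concentration estimate for products of fields that live on different scales.

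\subsection{Structure of the paper}

In Section~\ref{s:red} we deduce both theorems from the existence of suitable approximate solutions, Theorem~\ref{t:approx}. Section~\ref{s:casc} contains the multiscale construction and Section~\ref{s:micro} the microscopic corrector. The two are combined in Section~\ref{s:final}.

\subsection*{Notation and concentration estimates}

All estimates are proved on the torus $\T=(\Z/N\Z)^2$, with $t$ large and $N$ sufficiently large in terms of $t$. Constants, including those implied by $\lesssim$ and $\asymp$, depend only on $w$ and on exponents that have been fixed. We set
\[
M=\log t,\qquad m=\log\log t .
\]

Let $\sE=\T\times I$ be the set of active bonds. We write $\nabla_ef(x)=f(x+e)-f(x)$ and $\nabla f(x,i)=\nabla_{e_i}f(x)$ for $i\in I$. The adjoint of $\nabla$ is $\nabla^*$, and $e_1$ also stands for the indicator of the horizontal bonds. Let $\Omega=\R^\sE$ in the anisotropic case and $\Omega=\{\nabla\phi:\phi\in\R^\T\}$ in the isotropic case. On the torus, $\PP$ is the probability measure on $\Omega$ with density proportional to $e^{-H}$, where $H(\eta)=\sum_bV(\eta(b))$. Put $D_b=\partial/\partial\eta(b)$ and $D_x=\sum_b\nabla\mathbf 1_x(b)D_b$. Thus $D_x$ raises the local time at $x$, and its adjoint is $D_x^*=-D_x+\nabla^*V'(\eta)(x)$.

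A \emph{field} is a function $F(x,\eta)$. Its average over a uniform $x$ and $\eta\sim\PP$ is $\av F$, the corresponding norms are $\|F\|_p$, and $\|F\|=\|F\|_2$. Norms in $\ell^p(\T)$ are written $|\cdot|_p$. We set $\cD F(x)=D_xF(x)$. A field is \emph{stationary} if it is invariant under joint translations of $x$ and $\eta$. It is \emph{even} or \emph{odd} according to its parity under the reflection $x\mapsto-x$, $\phi\mapsto\phi(-\,\cdot)$. Both this reflection and the \emph{flip} $\eta\mapsto-\eta$ preserve $\PP$. In particular, odd fields are centred.

The density of $\eta(b)$ is $e^{-V}$ times an even log-concave function, by Pr\'ekopa's theorem. Hence $\E e^{V(\eta(b))/2}\le C$, and
\begin{equation}\label{e:mom}
\|w^{(j)}(\pm\eta(b))\|_p\le Cp^C,\qquad j\le3,\ p\ge2 .
\end{equation}

Call $\mathbf f\colon\Omega\to\R^\sE$ a \emph{derivative} of a function on $\Omega$ if it represents its differential on $\Omega$. The \emph{sensitivity} of a stationary field is $[F]_p=\inf\sum_b\|\mathbf f(b)\|_p$, where $\mathbf f$ runs over the derivatives of $F(0,\cdot)$. Clearly $[\kappa*F]_p\le|\kappa|_1[F]_p$, and
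\[
[FG]_p\le[F]_{p_1}\|G\|_{p_2}+\|F\|_{p_1}[G]_{p_2},\qquad 1/p=1/p_1+1/p_2 .
\]
Since $V''\ge1/C$, the measure $\PP$ satisfies a logarithmic Sobolev inequality \cite{BE}. By \cite{AS}, this gives $\|f-\E f\|_p\lesssim\sqrt p\,\big\|(\sum_b\mathbf f(b)^2)^{1/2}\big\|_p$ for $p\ge2$ and any derivative $\mathbf f$ of $f$. By the Minkowski and Young inequalities, stationary fields therefore satisfy
\begin{equation}\label{e:conc}
\|\kappa*(F-\av F)\|_p\lesssim\sqrt p\,|\kappa|_2\,[F]_p .
\end{equation}

Fix a smooth radial $\varrho\colon\R^2\to[0,1]$ equal to $1$ on $\{|k|\le1/2\}$ and to $0$ on $\{|k|\ge1\}$. For $r\ge1$, let $\Pi_r$ be the Fourier multiplier $\varrho(rk)$ in the variable $x$. For $r<1$ let $\Pi_r$ be the identity. The kernel $\zeta_r$ of $\Pi_r$ satisfies $|\zeta_r|_1\lesssim1$ and $|\zeta_r|_2\lesssim1/r$, and each difference gains a factor $1/r$.

A field has \emph{scale $r$} if its spectrum lies in $\{|k|\le1/r\}$. Such a field is a trigonometric polynomial in $x\in\R^2$, and $\partial$, $\dv$, $\Delta$ denote its continuous gradient, divergence and Laplacian. If $F$ is stationary and $S$ has scale $r$, then $\av{FS}=\av{S\,\Pi_{r/2}F}$. So \eqref{e:conc} gives
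\begin{equation}\label{e:fact}
|\av{FS}-\av F\av S|\lesssim r^{-1}[F]_2\|S\| .
\end{equation}

With $\Delta_\T$ the lattice Laplacian, put $\|F\|_{-1}=\|(t^{-1}-\Delta_\T)^{-1/2}F\|$. Then $\|\dv Y\|_{-1}\lesssim\|Y\|$, and
\begin{equation}\label{e:dyad}
\|F\|_{-1}\lesssim\sum_{L}L\|\Pi_LF\|,
\end{equation}
where $L$ runs over the powers of two in $[\frac12,\sqrt t]$.

Finally, for $i\in I$ let $\omega_i$ be obtained from $\eta(\cdot,i)$ by the multiplier $\mathrm ik_i/(e^{\mathrm ik_i}-1)$, and let $\omega_i=0$ for $i\notin I$. We only use the vector fields $\Pi_r\omega$ with $r\ge1$, which are odd. In the isotropic case $\Pi_r\omega=\partial\Pi_r\phi$.

The spectral density of $\omega_1$ is $\mathfrak v(1+O(|k|^2))$ in the anisotropic case. That of $\phi$ is $\asymp|k|^{-2}$ in the isotropic case. Here the upper bound is \eqref{e:conc}. The lower bound follows by Cauchy--Schwarz from the identities
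\[
\E\Big[\sum_x\kappa(x)\phi(x)\sum_y\psi(y)D_yH\Big]=\sum_x\kappa(x)\psi(x),\qquad
\E\Big[\Big(\sum_y\psi(y)D_yH\Big)^2\Big]=\av{V''}|\nabla\psi|_2^2,
\]
valid when $\sum\kappa=0$.

\section{From the environment process to the invariance principle}\label{s:red}

In this section we describe the Markov process formed by the walk and its slopes. We then state the properties of the approximate solutions and derive the main theorems from them.

\subsection{The walk and its environment}

On the torus, $(X_s,\eta_s)$ has generator $\cL=\sum_ec_e\nabla_e+\cD=-\cS+\cA$. Here $-\cS$ generates the walk with conductances $\frac12(w(\eta)+w(-\eta))$ on active bonds and $1$ on the others, while
\begin{equation}\label{e:A}
\cA F(x)=-\frac12\sum_{b\in\sE,\,b\ni x}V'(\eta(b))\nabla F(b)+\cD F(x)
=-D_x^*F(x)+\nabla^*\big(V'(\eta)\bar F\big)(x),
\end{equation}
with $\bar F(b)$ the mean of $F$ over the endpoints of $b$. The conductances are bounded below, so $\cS\gtrsim-\Delta_\T$. We set $\cE(F)=\sum_e\av{c_e|\nabla_eF|^2}$, which equals $2\av{F\cS F}$ for real periodic $F$.

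From now on $X_0$ is uniform and independent of $\eta_0\sim\PP$. The next lemma is the Yaglom reversibility of \cite{HTV}.

\begin{lemma}\label{l:rev}
The process $(X_s,\eta_s)$ is stationary, and its time reversal has generator $-\cS-\cA$.
\end{lemma}

\begin{proof}
Given $\eta_0$, the density of a path on $[0,t]$ is the product of the rates of its jumps times $\exp(-\int_0^t\sum_ec_e\dd s)$. The trajectory $(X_{t-s},-\eta_{t-s})$ has the same product of rates. Its integrated rate is smaller by $\int_0^tD_{X_s}H(\eta_s)\dd s=H(\eta_t)-H(\eta_0)$. For a fixed path, $\eta_0\mapsto-\eta_t$ preserves Lebesgue measure on $\Omega$. So $(X_{t-s},-\eta_{t-s})_{s\le t}$ has the law of $(X_s,\eta_s)_{s\le t}$, and both claims follow.
\end{proof}

By stationarity and \eqref{e:mom}, the number of jumps before time $t$ has moments bounded uniformly in $N$. The law of the walk up to its $j$-th jump depends continuously on finitely many slopes. Hence the walk on $\Z^2$ does not explode, and the lifted displacement on the torus converges to it in law and with all moments, along the sequence of $N$ that defines $\PP$.

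In the anisotropic case we may take the two environments to agree on a box of side $N$ centred at the starting point. The two walks then agree up to time $t$ with probability tending to one as $N\to\infty$. It therefore suffices to work on the torus.

\subsection{The It\^o trick}

We write $F_s=F(X_s,\eta_s)$ and $\cM_s(F)=F_s-F_0-\int_0^s(\cL F)_r\dd r$. This is a martingale with $\bE|\cM_s(F)|^2=s\,\cE(F)$. The following estimates are instances of the forward--backward decomposition of \cite{LZ}; compare \cite[Section 2.2]{CG}.

\begin{lemma}\label{l:ito}
Let $F$ be a $C^1$ field, and let $U$ be a $C^1$ field plus a multiple of $x_1$. Then
\begin{align}
\bE\sup_{s\le t}\Big|\int_0^sF_r\dd r\Big|^2&\lesssim t\|F\|_{-1}^2,\label{e:ito1}\\
\bE\sup_{s\le t}\Big|U_s-U_0-\int_0^sF_r\dd r\Big|^2&\lesssim t\big(\cE(U)+\|\cA U-F\|_{-1}^2\big).\label{e:ito2}
\end{align}
\end{lemma}

\begin{proof}
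Let $\hat\cM$ denote the martingales of the reversed process. By Lemma~\ref{l:rev}, the sum and the difference of $\cM_s(U)$ and $\hat\cM_t(U)-\hat\cM_{t-s}(U)$ are
\[
2\int_0^s(\cS U)_r\dd r\qquad\text{and}\qquad 2\Big(U_s-U_0-\int_0^s(\cA U)_r\dd r\Big).
\]
Apply the first identity to $G=(t^{-1}+\cS)^{-1}F$, which satisfies $t^{-1}\|G\|^2+\cE(G)\lesssim\|F\|_{-1}^2$. Doob's inequality gives \eqref{e:ito1}. The second identity and \eqref{e:ito1} give \eqref{e:ito2}.
\end{proof}

\subsection{Approximate solutions: Theorem~\ref{t:approx}}

\begin{theorem}\label{t:approx}
There are stationary $C^2$ fields $u',u''$ such that $U=x_1+u'+u''$ satisfies
\begin{equation}\label{e:small}
\|u'\|_M\le\sqrt t,\qquad \|u''\|_4+\sum_e\|\nabla_eU\|_8\le t^{1/10},
\end{equation}
and has the following further properties.
\begin{enumerate}
\item[(i)] In the anisotropic case there is a stationary field $q$ with $[q]_2+[q^2]_2\le\sqrt t/M^2$ and $2\|q\|^2=(1+o(1))\varsigma^2M^{2/3}$, such that
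\[
\|\cL U\|_{-1}+\sum_\pm\Big(\|(1+c_{\pm e_1})\nabla_{\pm e_1}U\|+\|\nabla_{\pm e_2}U\mp q\|\Big)=o(M^{1/3}).
\]
\item[(ii)] In the isotropic case $\cE(U)+\|\cA U\|_{-1}^2\le m^CM^{1/2}$. Furthermore, for each $\xi\in\frac{2\pi}N\Z\cap(0,t^{-1/2}]$ there is a $C^2$ field $U^\xi$ with
\[
t^{-1}\|U^\xi\|^2+\cE(U^\xi)+\|\cA U^\xi+\mathrm i\xi e^{\mathrm i\xi x_1}\|_{-1}^2\le m^CM^{-1/2}.
\]
\end{enumerate}
\end{theorem}

The maximum of $t+1$ variables with $L^p$ norm at most $A$ has $L^p$ norm at most $(t+1)^{1/p}A$. Hence \eqref{e:small} and stationarity give
\begin{equation}\label{e:bdry}
\bE\max_{j\in\Z\cap[0,t]}|(u'+u'')_j|^2+\bE\sup_{s\le t}|X_s-X_{\lfloor s\rfloor}|^2\lesssim t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:aniso}]
Let $\cM=\cM(U)$. By \eqref{e:ito1}, \eqref{e:bdry} and (i),
\[
\bE\sup_{s\le t}|X^1_s-X_0^1-\cM_{\lfloor s\rfloor}|^2=o(tM^{2/3}).
\]
Also $\cE(U)=(1+o(1))\varsigma^2M^{2/3}$ by (i). This gives the asymptotics of the variance.

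The coordinate $X^2$ is a martingale with predictable bracket $2s$. By (i), the bracket of $\cM$ is $2\int_0^sq_r^2\dd r+o(tM^{2/3})$, and the mixed bracket is $2\int_0^sq_r\dd r+o(tM^{1/3})$. These errors are in $L^1$, uniformly over $s\le t$. Moreover $\av q=o(M^{1/3})$, because $\av{\nabla_{e_2}U}=0$.

For $F=q$ or $F=q^2$, \eqref{e:conc} and \eqref{e:dyad} give $\|F-\av F\|_{-1}\lesssim M[F]_2\le\sqrt t/M$. By \eqref{e:ito1} we may thus replace $q$ and $q^2$ by their means, at a cost $O(t/M)$. So the bracket of the normalised martingale $(\cM_{st},X^2_{st})$ converges in $L^1$ to $s$ times the identity. Finally, the expected sum of the fourth powers of the jumps of $\cM$ up to time $t$ is $O(t^{7/5})$, by \eqref{e:small}.

Every sequence $t\to\infty$ has a subsequence along which these convergences hold conditionally on $\eta_0$, almost surely. The martingale invariance principle \cite[Theorem 7.1.4]{EK} completes the proof.
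\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iso}]
The upper bound follows from \eqref{e:ito2} with $F=0$, from \eqref{e:bdry}, and from the symmetry between the coordinates.

Now apply \eqref{e:ito2} to $U^\xi$ and let $N\to\infty$. For the walk on $\Z^2$ and all $0<\xi\le t^{-1/2}$ we get
\begin{equation}\label{e:wave}
\bE\Big|\int_0^te^{\mathrm i\xi X^1_s}\dd s\Big|^2\le\frac{t\,m^C}{\xi^2\sqrt M}.
\end{equation}
If $\sup_{s\le t}|X_s|\le1/\xi$, the integral has modulus at least $t/2$. This proves the probability estimate.

By stationarity of the increments, the left side of \eqref{e:wave} is at least $t^2(1-\frac12\xi^2\sup_{s\le t}\bE|X_s|^2)$. Choose $\xi$ so that the right side equals $t^2/2$. This gives $\sup_{s\le t}\bE|X_s|^2\ge t\sqrt M\,m^{-C}$. Apply this at time $jt$, where $j=\lceil m^{C'}\rceil$. By the triangle inequality in $L^2(\bP)$ and the upper bound,
\[
\sqrt{jt}\,M^{1/4}m^{-C}\le\sup_{s\le jt}(\bE|X_s|^2)^{1/2}\le j(\bE|X_t|^2)^{1/2}+\sqrt t\,M^{1/4}m^C .
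\]
For $C'$ large the last term is at most half of the left side, and the lower bound follows.
\end{proof}

\section{A multiscale family of observables}\label{s:casc}

In this section the drift is replaced by $-\bar a$ times a local average of $\omega$. The constant $\bar a\asymp1$ will be supplied by Proposition~\ref{p:micro}, and it equals $1/\mathfrak v$ in the anisotropic case. We put
\[
(\gamma,\vartheta)=(\tfrac23,\tfrac12)\ \text{ in the anisotropic case},\qquad(\gamma,\vartheta)=(\tfrac12,1)\ \text{ in the isotropic case}.
\]

Let $K=e^{m^5}$, $\delta=m^{-2}$ and $\lambda_k=(1+\delta)^{k-n}\log(\sqrt t/K)$, where $n$ is the largest integer for which $\lambda_0\ge m^9$. Then $n\lesssim m^3$. Define
\[
r_k=Ke^{\lambda_{k-1}}\quad(1\le k\le n+1),\qquad \ell_k=e^{\lambda_k},\quad R_k=\ell_k/K\quad(1\le k\le n),
\]
and let $\ell_0$ be the smallest power of two above $e^{m^6}$. Thus $\ell_{k-1}\ll r_k\ll R_k\ll\ell_k$ and $r_{n+1}=\sqrt t$. A quantity is \emph{negligible} if it is $O(e^{-cm^5})$. In particular $M^{Cn}/K$ is negligible.

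\subsection{Products of fields at different scales}

An \emph{atom of scale $\rho$} is a stationary field $G$ of scale $\rho$ with $\|G\|_M\le1$ and $[G]_M\le\rho$. The next lemma shows that multiplying a small odd field by even atoms does not create a large drift, however large the scales of the atoms are.

\begin{lemma}\label{l:prod}
Fix $p\in(2,4]$. Let $F$ be stationary and centred, and let $G_0,\dots,G_j$ be atoms of scales $\rho_0\le\dots\le\rho_j\le\sqrt t$, with $j\le3n$. If $FG_0$ is odd and $G_1,\dots,G_j$ are even, then
\[
\|FG_0\cdots G_j\|_{-1}\le M^{Cn}[F]_p .
\]
Without the parity assumptions, the same holds with an extra factor $\sqrt t/\rho_0$.
\end{lemma}

\begin{proof}
Let $G=G_0\cdots G_j$. By \eqref{e:dyad} it suffices to bound $L\|\Pi_L(FG)\|$ for $L\le\sqrt t$. The field $G$ has scale $\rho_0/(j+1)$. So $\Pi_L(FG)=\Pi_L(\tilde FG)$, where $\tilde F=\Pi_{(L\wedge\rho_0)/M}F$. By \eqref{e:conc},
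\[
\|\tilde F\|_p\lesssim M[F]_p/(L\wedge\rho_0).
\]
H\"older's inequality now settles the case $L\le\rho_0$, and also proves the last assertion.

If $L>\rho_0$, put $F'=\tilde FG_0$. This field is odd, hence centred. With $1/p'=1/p+1/M$,
\[
[F']_{p'}\le[\tilde F]_p+\rho_0\|\tilde F\|_p\lesssim M[F]_p .
\]
Since $F'G_1$ is odd, we can repeat the argument with $F'$ and $G_1,\dots,G_j$. If no atom is left, we apply \eqref{e:conc}. Each round costs a factor $CM$, and the exponent stays bounded away from $2$ because $n/M\to0$.
\end{proof}

\subsection{The family $(U_k,g_k,J_k)$}

Let $\sP$ be the projection of $\R^2$ onto the active directions. Set
\[
f_k=-\bar a\,\Pi_{\ell_k}\omega,\qquad \cA_k=f_k\cdot\partial+\cD .
\]
We split $f_{k-1}-f_k=h_k+h_k'$, where $h_k=-\bar a(\Pi_{r_k}-\Pi_{R_k})\omega$. The rest $h'_k$ occupies $O(m^9)$ octaves.

Starting from $\nu_0=\lambda_0^\gamma$, we define effective diffusivities recursively. Given $\nu_{k-1}$, let $\sN_k=\nu_{k-1}\sP+(1-\sP)$ and
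\[
v_k=(-\dv\sN_k\partial)^{-1}h_k,\qquad (B_k)_{ji}=\partial_j(v_k)_i,\qquad \av{v_k\otimes h_k}=\av{B_k^T\sN_kB_k}=\sigma_k\sP .
\]
The last matrix is a multiple of $\sP$ by the symmetries of the lattice. Put $\nu_k=\nu_{k-1}+\sigma_k$ and $\delta_k=\sigma_k/\nu_{k-1}$. When $k$ is fixed we often drop it, and then $\nu$ means $\nu_{k-1}$.The divergence of a matrix acts on its first index, so that $h=-\dv(\sN B)$. A direct computation shows that
\begin{equation}\label{e:stress}
(h\cdot\partial)v=\dv Q,
\end{equation}
where $Q=Q_k$ is the centred version of
\[
-\nu\,(\tr B)\big(B-\tfrac12\tr B\big)\quad\text{(isotropic)},\qquad
-\begin{pmatrix}\frac12(\nu B_{11}^2-B_{21}^2)&0\\ B_{11}B_{21}&0\end{pmatrix}\quad\text{(anisotropic)}.
\]

\begin{lemma}\label{l:nu}
We have $\nu_k\asymp\lambda_k^\gamma$ and $\delta_k\asymp\delta$. Up to a negligible error, $\av{B^T\sP B}=\vartheta\delta_k\sP$. Moreover $\|\sN^{1/2}B\|_8^2\lesssim\sigma_k$. In the anisotropic case $2\nu_n=(1+o(1))\varsigma^2M^{2/3}$.
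\end{lemma}

\begin{proof}
Note that $\log(R_k/r_k)=(1+o(1))(\lambda_k-\lambda_{k-1})$, uniformly in $k$. In the isotropic case, the bounds on the spectral density give $\sigma_k\asymp(\lambda_k-\lambda_{k-1})/\nu$. In the anisotropic case we use
\[
\int_0^{2\pi}\frac{\nu\cos^2\theta\dd\theta}{(\nu\cos^2\theta+\sin^2\theta)^2}
=\int_0^{2\pi}\frac{\sin^2\theta\dd\theta}{(\nu\cos^2\theta+\sin^2\theta)^2}=\frac\pi{\sqrt\nu}.
\]
For $N$ large, this shows that $\nu\av{B_{11}^2}$ and $\av{B_{21}^2}$ both equal $\sigma_k/2$ up to negligible errors, and that
\[
\sigma_k=(1+o(1))\frac{\bar a(\lambda_k-\lambda_{k-1})}{2\pi\sqrt\nu}.
\]

In both cases $\delta_k\nu_{k-1}^{1/\gamma}\asymp\lambda_k-\lambda_{k-1}$. This gives first $\nu_k^{1/\gamma}\gtrsim\lambda_k$, then $\delta_k\lesssim\delta$, and then the reverse bounds. In the anisotropic case, summing the increments gives $\nu_n^{3/2}=(1+o(1))\frac{3\bar a}{4\pi}\cdot\frac M2$, as claimed. The $L^8$ bound is \eqref{e:conc}.
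\end{proof}

We now construct a function $U_k$, an approximate gradient $g_k$ and a flux $J_k$, by descending induction on $k$. There are two choices of data at level $n$:
\[
\text{(a)}\quad U_n=x_1,\ g_n=e_1,\ J_n=-\nu_ne_1;\qquad
\text{(b)}\quad U_n=0,\ g_n=0,\ J_n=e^{\mathrm i\xi x_1}e_1 .
\]
In case (a) we put $\xi=0$. With $z_k=-\sP J_k/\nu_{k-1}$, set
\begin{equation}\label{e:rec}
U_{k-1}=U_k+v_k\cdot z_k,\qquad g_{k-1}=g_k+B_kz_k,\qquad J_{k-1}=J_k-\sN_kB_kg_k+(\sigma_k+Q_k)z_k .
\end{equation}

By induction, $g_k$ and $J_k$ are $e^{\mathrm i\xi x_1}$ times polynomials of degree at most $2n$ in the entries of $B_{k+1},\dots,B_n$. The moduli of their coefficients sum to at most $M^{Cn}$. In particular $g_k$, $J_k$ and $\partial U_k$ have scale $r_{k+1}/M$.

Write $\Pi_{r_k}-\Pi_{R_k}$ as a sum of at most $M$ operators $\Pi_\rho-\Pi_{\rho'}$ with $\rho\le\rho'\le2\rho$. This splits $v_k$ and $B_k$ into \emph{pieces}. A piece $v^\rho$ of $v_k$ is odd, linear in $\eta$, and of scale $\rho$. For $d\ge0$ and $p\ge2$ it satisfies
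\begin{equation}\label{e:piece}
\|\partial^dv^\rho\|_p+\rho^{-1}[\partial^dv^\rho]_p+\rho^2|\cD\partial^dv^\rho|\le\sqrt p\,M^CC^d\rho^{1-d}.
\end{equation}
Here $\cD\partial^dv^\rho$ is a constant, and by parity it vanishes when $d$ is even.

\begin{lemma}\label{l:rem}
Fix $p\in(2,4]$, and let $(S,d,r)$ be one of the following:
\begin{itemize}
\item $S$ is a component of $\partial^dg_k$, $\partial^dJ_k$ or $\partial^{d+1}U_k$, with $d\ge0$ and $r=r_{k+1}$;
\item $S$ is a component of $\cD J_k$ or $\cD\partial U_k$, with $d=2$ and $r=r_{k+1}$;
\item $S$ is a component of $f_k\otimes\partial^{d-1}J_k$, with $k\ge1$, $d\in\{1,2\}$ and $r=\ell_k$.
\end{itemize}
Then, for every centred stationary $F$ of parity $(-1)^{d+1}$,
\[
\|S\|_M\le M^{Cn}(M/r)^d,\qquad \|FS\|_{-1}\le M^{Cn}(M/r)^d[F]_p .
\]
Moreover, $\|\partial U_k-g_k\|_{16}$ is negligible.
\end{lemma}

\begin{proof}
Recall that $U_k=U_n+\sum_{j>k}v_j\cdot z_j$. Split all linear fields into pieces and apply Leibniz' rule, which holds for both $\partial$ and $\cD$. This writes $S$ as a sum of monomials, whose coefficients have total modulus at most $M^{Cn}(Cn)^d$. We treat $f_k$ as a once differentiated piece of $B$ of scale $\ell_k$, since it has the same parity and satisfies the same bounds.

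Fix a monomial. Let $\rho\ge r$ be the least scale of the pieces from which it arose, or $\rho=r$ if there are none. If an undifferentiated piece of some $v_j$ is present, its scale is $\rho$. Up to factors $M^C$, the undifferentiated pieces of the $B_j$ are even atoms. Let $G_0$ be the product of all remaining factors except $e^{\mathrm i\xi x_1}$.

Suppose first that no derivative falls on $e^{\mathrm i\xi x_1}$. Then $G_0$ has parity $(-1)^d$. A piece of $B_j$ that is differentiated $d'\ge1$ times has size $\rho^{-d'}$ and sensitivity $\rho^{1-d'}$ at most, up to the prefactor in \eqref{e:piece}. Hence $\rho^dG_0$ is $M^{Cn}C^d$ times an atom of scale $\rho/M$, and Lemma~\ref{l:prod} applies. Multiplication by $e^{\mathrm i\xi x_1}$ changes $\|\cdot\|_{-1}$ by a bounded factor, because $\xi\le t^{-1/2}$.

If some derivative falls on $e^{\mathrm i\xi x_1}$, the bound on $G_0$ improves by $\rho\xi\le\rho/\sqrt t$. This pays for the use of the last assertion of Lemma~\ref{l:prod}.

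Finally, $\partial U_k-g_k=\sum_{j>k}\sum_i(v_j)_i\partial(z_j)_i$, and the $j$-th term has norm at most $M^{Cn}R_j/r_{j+1}$.
\end{proof}

\subsection{One step of the recursion}

We first extend \eqref{e:stress} to the part $h'$ of the drift that was left out.

\begin{lemma}\label{l:gap}
There is an even centred stationary $Q'$ with $(h_k'\cdot\partial)v_k=\dv Q'$, $\|Q'\|_4\le m^C\nu^{1/4}$ and $[Q']_4\le M^C\ell_k$.
\end{lemma}

\begin{proof}
The left side is odd, so at the end we may replace $Q'$ by its centred even part. It suffices to treat one of the $O(m^9)$ pieces $h^\rho$ of $h'$. Its spectrum lies in $\{\frac1{4\rho}\le|k|\le\frac1\rho\}$, and $\|h^\rho\|_8\lesssim1/\rho$. Let $\tilde v=(\Pi_{\rho/4}-\Pi_{8\rho})v$.

The product $(h^\rho\cdot\partial)(v-\tilde v)$ has spectrum in $\{\frac1{8\rho}\le|k|\le\frac12\}$. On this set, $\partial\Delta^{-1}$ is convolution with a kernel of $\ell^1$ norm $O(\rho)$. Only $\sP B$ enters the product, and $\|\sP B\|_8\lesssim1$. So applying $\partial\Delta^{-1}$ gives a flux with $L^4$ norm $O(1)$ and sensitivity at most $M^C\ell_k$.

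For the other part, let $\psi$ be $(\Pi_{\rho/8}-\Pi_{16\rho})$ applied to $\phi$ in the isotropic case, and to $\rho\,\omega_1$ in the anisotropic case. Then $\|\psi\|_8\lesssim1$ and $[\psi]_8\lesssim\rho$. Each term of $(h^\rho\cdot\partial)\tilde v$ has the form $(\kappa*\psi)(\kappa'*\psi)$, where $\kappa$ and $\kappa'$ are Schwartz kernels on $\R^2$ of opposite parities. Symmetrising in $(y,y')\mapsto(-y,-y')$, we find that it equals
\[
-\frac12\dv\iint\kappa(y)\kappa'(y')(y+y')\int_0^1\psi\big(x-y+s(y+y')\big)\,\psi\big(x-y'+s(y+y')\big)\dd s\dd y\dd y' .
\]

It remains to check that $\iint|\kappa(y)\kappa'(y')||y+y'|\dd y\dd y'\lesssim\nu^{1/4}$. By scaling we may take $\rho=1$, and the isotropic case is then immediate. In the anisotropic case $\hat\kappa'$ is a smooth cutoff to an annulus times $k_1/(\nu k_1^2+k_2^2)$. So $|\partial^j\hat\kappa'|\lesssim\nu^{(j-1)/2}/(1+\sqrt\nu|k_1|)$, and
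\[
\int(1+|y|)|\kappa'(y)|\dd y\lesssim\|\hat\kappa'\|_{H^1}^{1/2}\|\hat\kappa'\|_{H^3}^{1/2}\lesssim(\nu^{-1/4}\nu^{3/4})^{1/2}.\qedhere
\]
\end{proof}

We measure the active components of gradient and flux by
\[
\cH_k=\nu_k\|\sP g_k\|^2+\nu_k^{-1}\|\sP J_k\|^2 .
\]
By \eqref{e:fact} and Lemma~\ref{l:rem}, consider a stationary field with sensitivity at most $M^C\ell_k$, multiplied by a quadratic expression in $g_k$, $J_k$ and their conjugates. The mean of this product factorises, up to a negligible error. We call this \emph{factorisation}.

\begin{proposition}\label{p:step}
Up to a negligible error,
\[
\big\|(\cA_{k-1}U_{k-1}-\dv J_{k-1})-(\cA_kU_k-\dv J_k)\big\|_{-1}^2\le m^C\nu_k^{-1/2}\cH_k .
\]
\end{proposition}

\begin{proof}
Put $\tilde h=h+h'=\dv\Sigma$, where $\Sigma=-\sN B+G$ and $G=\partial\Delta^{-1}h'$. Then $\|G\|_4\le m^C$. Also put $\tilde Q=Q+Q'$. We have
\[
\cA_{k-1}U_{k-1}-\cA_kU_k=\tilde h\cdot\partial U_k+z\cdot(\tilde h\cdot\partial)v+v\cdot(\tilde h\cdot\partial)z+\cA_k(v\cdot z).
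\]
With repeated indices summed, and using $\cD v=0$, these four terms are
\begin{align*}
&\dv(\Sigma\,\partial U_k)-\Sigma_{lj}\partial_l\partial_jU_k,\\
&\dv(\tilde Qz)-\tilde Q_{ji}\partial_jz_i,\\
&\partial_l(v_i\Sigma_{lj}\partial_jz_i)-v_i\Sigma_{lj}\partial_l\partial_jz_i-(B^T\Sigma)_{ij}\partial_jz_i,\\
&B_{ji}(f_k)_jz_i+v_i(f_k)_j\partial_jz_i+v_i\cD z_i .
\end{align*}

The fields $\Sigma$, $\tilde Q$ and $B^T\Sigma-\av{B^T\Sigma}$ are even and centred, with sensitivity at most $M^C\ell_k$. The field $v\Sigma$ is odd, with sensitivity at most $M^C\ell_k^2$. Since $r_{k+1}=K\ell_k$, Lemma~\ref{l:rem} shows that the non-divergence terms containing these fields are negligible in $\|\cdot\|_{-1}$. So is the fourth line, because $[B]_4\le M^CR_k$, $[v]_4\le M^CR_k^2$ and $\ell_k=KR_k$. The fluxes $v_i\Sigma_{lj}\partial_jz_i$ and $\Sigma(\partial U_k-g_k)$ are negligible in $L^2$.

Next, $-\av{B^T\Sigma}=\av{v\otimes\tilde h}=\sigma\sP+\av{v\otimes h'}$. The last matrix is $O(1)$, since the spectra of $v$ and $h'$ share $O(1)$ octaves and $\sN\ge1$. Comparing with \eqref{e:rec}, what is left is the divergence of
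\[
G\,\sP g_k+\big(Q'+\av{h'\otimes v}\big)z .
\]
By factorisation, its squared norm is at most $m^C\nu^{1/2}(\|\sP g_k\|^2+\|z\|^2)$ plus a negligible error.
\end{proof}

\subsection{Energy estimates and the limiting diffusivity}

Set $\cZ=\nu_n^{\vartheta-1}\cH_n$. For the data (a) we have $\cZ\asymp M^{1/3}$ in the anisotropic case and $\cZ\asymp M^{1/2}$ in the isotropic case. We use the data (b) only in the isotropic case, where $\cZ\asymp M^{-1/2}$. Superscripts $(1)$ and $(2)$ denote components.

\begin{proposition}\label{p:macro}
We have
\begin{equation}\label{e:macro}
\|\sP g_0\|^2+\|\sP J_0\|^2+\|\cA_0U_0-\dv J_0+\mathrm i\xi e^{\mathrm i\xi x_1}\|_{-1}^2\le m^C\cZ .
\end{equation}
In the anisotropic case, furthermore,
\begin{equation}\label{e:vert}
\|g_0^{(2)}\|^2=(1+o(1))\nu_n,\qquad\|g_0^{(2)}+J_0^{(2)}\|^2=o(\nu_n).
\end{equation}
\end{proposition}

\begin{proof}
We use factorisation throughout and omit negligible errors. Both $B$ and $Q$ are centred, and $\av{B\otimes Q}=0$ by the flip symmetry. Lemma~\ref{l:nu} gives $\|\sP Q\|\lesssim\sigma_k$. So \eqref{e:rec} yields
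\begin{align*}
\|\sP g_{k-1}\|^2&=\|\sP g_k\|^2+\vartheta\delta_k\nu^{-2}\|\sP J_k\|^2,\\
\|\sP J_{k-1}\|^2&=\big(1-2\delta_k+O(\delta^2)\big)\|\sP J_k\|^2+\vartheta\delta_k\nu^2\|\sP g_k\|^2 .
\end{align*}
Since $\nu_k=(1+\delta_k)\nu$, it follows that $\cH_{k-1}=(1-(1-\vartheta)\delta_k+O(\delta^2))\cH_k$. As $n\delta^2\lesssim1/m$, we obtain
\begin{equation}\label{e:H}
\cH_k=(1+O(1/m))\Lambda_k\cH_n,\qquad\Lambda_k=\prod_{j>k}\big(1-(1-\vartheta)\delta_j\big)\asymp(\nu_k/\nu_n)^{1-\vartheta}.
\end{equation}

This bounds the first two terms of \eqref{e:macro}, because $\nu_0\le m^C$. It also gives $\nu_k^{-1/2}\cH_k\lesssim\cZ$, so we can sum Proposition~\ref{p:step} over $k$. At level $n$, the expression $\cA_nU_n-\dv J_n+\mathrm i\xi e^{\mathrm i\xi x_1}$ vanishes in case (b). In case (a) it equals $f_n^{(1)}$, and $\|f_n\|_{-1}^2\lesssim\log K$. This proves \eqref{e:macro}.

Now consider the anisotropic case. The same computation gives
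\[
\av{J^{(1)}_{k-1}g^{(1)}_{k-1}}=(1-\delta_k/2)\av{J_k^{(1)}g_k^{(1)}},\qquad\text{so}\qquad\av{J_k^{(1)}g_k^{(1)}}=-\nu_n\Lambda_k .
\]
Since $\cH_n=2\nu_n$, \eqref{e:H} implies
\[
\nu_k^{-1}\|J_k^{(1)}+\nu_kg_k^{(1)}\|^2=\cH_k-2\nu_n\Lambda_k\lesssim\nu_n\Lambda_k/m .
\]
Consequently $\nu_k\|z_k\|^2=(1+o(1))\nu_n\Lambda_k$ and $\nu_k\|z_k-\sP g_k\|^2\lesssim\nu_n\Lambda_k/m$, uniformly in $k$.

At step $k$, the field $g^{(2)}$ changes by $B_{21}z^{(1)}$, and $g^{(2)}+J^{(2)}$ changes by $B_{21}(z^{(1)}-g^{(1)})+Q_{21}z^{(1)}$. By factorisation, these increments are orthogonal to the previous values. We have $\av{B_{21}^2}=\sigma_k/2$ and $\av{Q_{21}^2}\lesssim\delta\sigma_k$. Hence
\[
\|g_0^{(2)}\|^2=(1+o(1))\nu_n\sum_k\tfrac12\delta_k\Lambda_k,\qquad\|g_0^{(2)}+J_0^{(2)}\|^2\lesssim\frac{\nu_n}m\sum_k\delta_k\Lambda_k .
\]
The sum $\sum_k\frac12\delta_k\Lambda_k$ telescopes to $1-\Lambda_0=1-o(1)$.
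\end{proof}

Formula \eqref{e:H} explains the difference between our two theorems. When $\vartheta=\frac12$, almost all of the energy passes to the vertical direction before the lattice scale is reached, so a crude treatment of that scale is harmless. When $\vartheta=1$, all of it arrives there.

\section{Estimates for the microscopic corrector}\label{s:micro}

The aim of this section is the following fluctuation--dissipation estimate.

\begin{proposition}\label{p:micro}
There are $c>0$ and $p\in(2,4)$ with the following property. For every large power of two $\ell$ and all large $N$, there are $\bar a\asymp1$ and stationary $C^2$ fields $\chi_i$, $i\in I$, which are odd and invariant under the flip. With $F_i=\cA(x_i+\chi_i)$, they satisfy
\begin{gather}
\|\chi_i\|_{16}+[\chi_i]_{16}+[F_i]_4\le\ell,\label{e:m1}\\
\sum_e\|\nabla_e\chi_i\|+\sup_{1/2\le L\le\ell}L\|\Pi_LF_i\|\le(\log\ell)^C,\label{e:m2}\\
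\big[\Pi_\ell(F_i+\bar a\omega_i)\big]_p\le\ell^{-c},\label{e:m3}
\end{gather}
where $L$ runs over powers of two. In the anisotropic case $\bar a=1/\mathfrak v$.
\end{proposition}

By symmetry we may take $i=1$, and we drop the index.

\subsection{Definition and a priori estimates}

In this section only, $\eta_s$ denotes the Langevin dynamics
\[
\mathrm d\eta_s=-\nabla\nabla^*V'(\eta_s)\dd s+\sqrt2\,\nabla\mathrm d\beta_s
\]
on $\R^\sE$, driven by independent Brownian motions $\beta(x)$. It is reversible for $\PP$ and has generator $-\cG$, where $\cG=\sum_xD_x^*D_x$. Put $a_s=V''(\eta_s)$, and let $P_{s,r}$ be the propagator of $\partial_s+\nabla^*a_s\nabla$. It is a doubly stochastic matrix. For small $\mu>0$ define
\[
\cB=\sum_xV'(\eta(x,1)),\qquad\Phi(\eta)=\int_0^\infty e^{-\mu s}\E_\eta\cB(\eta_s)\dd s,\qquad\chi(x)=-D_x\Phi .
\]
The function $\Phi$ changes sign under both the reflection and the flip. So $\chi$ has the symmetries claimed.

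\begin{lemma}\label{l:poly}
The function $\Phi$ is $C^3$. There is $C$ such that, for $1\le j\le3$ and all $p,A\ge1$,
\[
\|D_{b_1}\cdots D_{b_j}\Phi\|_p\le C_{p,A}\,\mu^{-C}\big(1+\sqrt\mu\,\mathrm{diam}\{b_1,\dots,b_j\}\big)^{-A}.
\]
\end{lemma}

\begin{proof}
Let $Y$ be the walk with conductances $a_s$, started uniformly. The pair $(\eta_s,Y_s)$ is stationary and reversible. So $Y_s-Y_r$ is half the difference of a forward and a backward martingale. Burkholder's inequality and \eqref{e:mom} give $\|Y_s-Y_r\|_p\le C_p(1+\sqrt{s-r})$. Since $0\le P_{s,r}\le1$, it follows that
\[
\|P_{s,r}(x,y)\|_p\le C_{p,A}\big(1+|x-y|/\sqrt{1+s}\big)^{-A},\qquad 0\le r\le s .
\]

The variation $\theta_s=D_{b_1}\cdots D_{b_j}\eta_s$ solves $\partial_s\theta=-\nabla\nabla^*(a\theta+f)$. Here $f$ is a sum of products of $V'''$ or $V''''$ with lower variations, and $f=0$ if $j=1$. Thus
\begin{equation}\label{e:var}
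\theta_s=\theta_0-\int_0^s\nabla P_{s,r}\nabla^*(a_r\theta_0+f_r)\dd r .
\end{equation}
By H\"older's inequality and induction on $j$,
\[
\|\theta_s(b)\|_p\le C_{p,A}(1+s)^C\prod_{l\le j}\big(1+|b-b_l|/\sqrt{1+s}\big)^{-A}.
\]
Now differentiate $\cB(\eta_s)$ and integrate in $s$. Differentiation under the expectation is justified because, on a fixed torus, $\eta_s$ has Gaussian tails uniformly in $s$ and locally uniformly in $\eta_0$.
\end{proof}

Since $(\mu+\cG)\Phi=\cB$, the second expression in \eqref{e:A} gives the key identity
\begin{equation}\label{e:key}
\sum_xF(x)=-\cB+\cG\Phi=-\mu\Phi\qquad\text{on }\R^\sE .
\end{equation}
Applying $D_x$ to the equation for $\Phi$ gives $(\mu+\cG)\chi=-\nabla^*a(e_1+\nabla\chi)$. Testing with $\chi$, we obtain
\begin{equation}\label{e:en}
\|\nabla\chi\|^2+\sum_y\|D_y\chi(0)\|^2\lesssim1 .
\end{equation}

The next lemma says that the right side of \eqref{e:key} is close to a multiple of the total slope.

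\begin{lemma}\label{l:hom}
There are $c>0$ and, for each $\mu$ and large $N$, a number $\bar a\asymp1$ such that $\|\mu D_b\Phi-\bar a\,e_1(b)\|\lesssim\mu^c$. In the anisotropic case $\bar a=1/\mathfrak v$, and $\|\chi\|\lesssim\log(1/\mu)$.
\end{lemma}

\subsection{Proof of Lemma~\ref{l:hom} in the anisotropic case}

Let $\bar a=1/\mathfrak v$ and $\Xi(u)=V'(u)-\bar au$. Write $\eta^j=\eta(je_1,1)$ and $S_L=\eta^0+\dots+\eta^{L-1}$. Put $\Xi^L=\E[\Xi(\eta^0)\,|\,S_L]$. We claim that
\begin{equation}\label{e:ens}
\|\Xi^L\|\lesssim L^{-3/2}.
\end{equation}
By integration by parts and symmetry, $\Xi(\eta^0)$ is orthogonal to polynomials of degree at most two in $\eta^0$. Three applications of the Poincar\'e inequality therefore give $|\E[\Xi(\eta^0)\psi(\eta^0)]|\lesssim\|\psi'''(\eta^0)\|$.

Let $L\ge4$ and take $\psi(\eta^0)=\E[f(S_L)\,|\,\eta^0]$. Let $T_1,T_2,T_3$ be the averages of $V'(\eta^j)$ over three disjoint sets of $\lfloor(L-1)/3\rfloor$ indices in $[1,L)$. Integrating by parts once in each set gives $\psi'''=\E[f(S_L)T_1T_2T_3\,|\,\eta^0]$. Hence $\|\psi'''\|\lesssim L^{-3/2}\|f(S_L)\|$, which proves \eqref{e:ens}.

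The total slope is conserved by the dynamics. So $\Psi=\Phi-\mu^{-1}\bar a\sum_b\eta(b)$ solves $(\mu+\cG)\Psi=\sum_b\Xi(\eta(b))$, and $D_x\Psi=-\chi(x)$. By translation invariance,
\[
\mu N^{-2}\|\Psi\|^2+\|\chi\|^2=\E[\Xi^1\Psi].
\]

Condition on $S_{2L}$ and on all the other slopes. Then $\Xi^L-\Xi^{2L}$ has mean zero. By uniform convexity and the discrete Poincar\'e inequality, the expected conditional variance of $\Psi$ is
\[
\lesssim L^2\sum_{0<j<2L}\|D_{je_1}\Psi\|^2\lesssim L^3\|\chi\|^2 .
\]
So \eqref{e:ens} gives $|\E[(\Xi^L-\Xi^{2L})\Psi]|\lesssim\|\chi\|$. Averaging over translations and using independence, we also get $|\E[\Xi^L\Psi]|\lesssim\|\Psi\|/(LN)$. We telescope over powers of two up to $L\asymp\mu^{-1/2}$, and conclude that
\[
\sqrt\mu\,N^{-1}\|\Psi\|+\|\chi\|\lesssim\log(1/\mu).
\]

It remains to bound $G(x)=\mu D_{(x,1)}\Psi=\mu D_{(x,1)}\Phi-\bar a$. Its mean is $\mu N^{-2}\E[\cB\Psi]=O(\sqrt\mu\log(1/\mu))$. Its increments are $G(x)-G(x-e_1)=\mu\chi(x)$. Thus, for $L=\lceil\mu^{-2/3}\rceil$,
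\[
\|G(3Le_1)-G(0)\|\lesssim\mu^{1/3}\log(1/\mu).
\]
By Lemma~\ref{l:poly} and the Poincar\'e inequality, $G(x)$ is within $O(\mu)$ in $L^2$ of a function of the slopes at distance at most $L$ from $x$. These approximations at $0$ and at $3Le_1$ are independent. Therefore $\|G\|\lesssim\mu^{1/4}$.\qed

\subsection{Proof of Lemma~\ref{l:hom} in the isotropic case}

We use the following special case of \cite[Theorem 2.4]{ACS}. Let $\mathcal C_\rho=[-\rho^2,0]\times\{x\in\Z^2:|x_1|+|x_2|\le\rho\}$.

\medskip
\noindent\emph{For every $A$ there are $\tau,\tau'\in(0,1)$ such that the following holds for all large $\rho$. Suppose that $\partial_sf=-\nabla^*\tilde a_s\nabla f$ on $\mathcal C_\rho$, that $\tilde a\ge1/A$, and that the space-time average of $\tilde a^4$ over the bonds meeting $\mathcal C_\rho$ is at most $A$. Then $\osc_{\mathcal C_{\tau\rho}}f\le\tau'\osc_{\mathcal C_\rho}f$.}
\medskip

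Put $\epsilon=\mu^{1/8}$. The Langevin dynamics is a strict contraction on each of the spaces $\Omega$ and $\epsilon e_1+\Omega$. So it has stationary solutions $\eta_s=\nabla\phi_s$ and $\eta_s^\epsilon=\epsilon e_1+\nabla\phi_s^\epsilon$, $s\in\R$, driven by the same noise and jointly stationary in space and time. We normalise $\phi_s$ and $\phi^\epsilon_s$ to have zero sum. Inequality \eqref{e:conc} holds for the law of $\eta_s^\epsilon$ too, and $e^{C|\eta_s^\epsilon(b)|}$ has bounded moments.

Let $W^\epsilon=(\phi^\epsilon-\phi)/\epsilon$, and let $a^\epsilon$ be the average of $V''$ between $\eta$ and $\eta^\epsilon$. Then
\[
\partial_sW^\epsilon=-\nabla^*\mathbf j^\epsilon,\qquad\mathbf j^\epsilon=a^\epsilon(e_1+\nabla W^\epsilon)=\frac{V'(\eta^\epsilon)-V'(\eta)}\epsilon .
\]
We compare $W^\epsilon$ with $W_s=-\int_{-\infty}^se^{-\mu(s-r)}P_{s,r}\nabla^*(a_re_1)\dd r$, which solves
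\[
(\partial_s+\mu)W=-\nabla^*\mathbf j,\qquad\mathbf j=a(e_1+\nabla W).
\]
Testing each equation with its solution gives
\[
\|\nabla W^\epsilon\|\lesssim1,\qquad\bar a:=\av{\mathbf j\cdot e_1}=\mu\|W\|^2+\av{a|e_1+\nabla W|^2}\asymp1 .
\]
Hence $\|\mathbf j\|_{3/2}\lesssim1$. We also have $\|W\|_4\lesssim1/\mu$ and $\|\nabla W^\epsilon\|_4\lesssim1/\epsilon$. By reflection in the horizontal axis, $\av{\mathbf j}=\bar ae_1$.

Put $\mathbf q=\int_0^\infty\mu e^{-\mu s}\mathbf j_{-s}\dd s$, so that $\mu W_0=-\nabla^*\mathbf q$. By \eqref{e:var} with $j=1$ and Fubini's theorem,
\[
D_b\Phi=\E_\eta\int_0^\infty e^{-\mu r}a_r\Big(e_1-\nabla\int_r^\infty e^{-\mu(s-r)}P_{s,r}^T\nabla^*(a_se_1)\dd s\Big)(b)\dd r .
\]
Reversing time, this says that $\mu D_b\Phi=\E[\mathbf q(b)\,|\,\eta_0]$. So it suffices to prove $\Var\mathbf q(b)\lesssim\epsilon^c$.

\medskip
\noindent\emph{Step 1: the two dynamics are close.} Let $\rho=\lceil1/\epsilon\rceil$ and $\Theta=\phi^\epsilon-\phi$. Applying \eqref{e:conc} to each of the two fields, we get for $|x|\le\rho$
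\[
\|\Theta_s(x)-\Pi_\rho\Theta_s(0)\|_p\le C_p\sqrt{\log\rho},\qquad\|\partial_s\Pi_\rho\Theta_s(0)\|_p\le C_p\rho^{-2},\qquad\|\partial_s\Theta_s(x)\|_p\le C_p .
\]
Taking the maximum over sites and unit time intervals gives $\|\osc_{\mathcal C_\rho}\Theta\|_p\le C_p\rho^{4/p}\sqrt{\log\rho}$ for every $p$.

The function $\epsilon x_1+\Theta$ solves the heat equation with conductances $a^\epsilon\lesssim\cosh(C\eta)+\cosh(C\eta^\epsilon)$. Consider a geometric sequence of radii between $\sqrt\rho$ and $\rho$. By \eqref{e:conc}, the quoted result applies at all these radii with one fixed $A$, outside an event of probability $O(\epsilon^p)$ for every $p$. Iterating it gives
\[
|\eta_0^\epsilon(0,i)-\eta_0(0,i)|\lesssim\epsilon^\alpha\Big(1+\osc_{\mathcal C_\rho}\Theta\Big)
\]
outside this event, with a fixed $\alpha>0$. Therefore $\|a^\epsilon-a\|_p\le C_p\epsilon^{\alpha/2}$ for every $p$. H\"older's inequality with $p$ large, and interpolation between $L^2$ and $L^4$, now give
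\[
\|(a-a^\epsilon)(e_1+\nabla W^\epsilon)\|\lesssim\epsilon^{\alpha/4}.
\]

\noindent\emph{Step 2: the two fluxes are close.} We have
\[
\mathbf j-\mathbf j^\epsilon=a\nabla(W-W^\epsilon)+(a-a^\epsilon)(e_1+\nabla W^\epsilon).
\]
Testing the difference of the two equations with $W-W^\epsilon$ gives
\[
\|\nabla(W-W^\epsilon)\|^2\lesssim\epsilon^{\alpha/2}+\mu|\av{WW^\epsilon}| .
\]
Let $L=\epsilon^{-2}$. Using $\mu W_0=-\nabla^*\mathbf q$ and \eqref{e:conc},
\[
\mu|\av{WW^\epsilon}|\le\mu\|W\|\,\|(1-\Pi_L)W^\epsilon\|+\|\mathbf q\|_{3/2}\|\Pi_L\nabla W^\epsilon\|_3\lesssim\sqrt\mu L+\frac1{\epsilon L}\lesssim\epsilon .
\]
Interpolating once more with the $L^4$ bounds, we obtain $\|\mathbf j-\mathbf j^\epsilon\|\lesssim\epsilon^c$.

\medskip
\noindent\emph{Step 3: time averages concentrate.} Let $f=V'(\eta(b))$, and let $\mathcal P_s$ be the Langevin semigroup, at either tilt. Then
\[
\Var(\mathcal P_Tf)=2\int_T^\infty\sum_y\|D_y\mathcal P_sf\|^2\dd s\le2\int_T^\infty\E[a_s(b)^2Z_s]\dd s,\qquad Z_s=\sum_y|\nabla P_{s,0}(b,y)|^2,
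\]
where $\nabla$ acts on the first variable.

Since $a\ge1/C$, Nash's inequality shows that the rows and columns of $P_{s,0}-N^{-2}$ have squared $\ell^2$ norm $O(1/s)$. Hence $Z_s\lesssim1/s$. As in \cite{DD}, translation invariance gives $\E Z_s\le\E|\nabla P_{s,0}(\cdot,0)|_2^2$. The energy estimate then yields $\int_T^{2T}\E Z_s\dd s\lesssim1/T$. Consequently
\[
\int_T^{2T}\E[a_s^2Z_s]\dd s\lesssim T^{-1/2}\int_T^{2T}(\E Z_s)^{1/2}\dd s\lesssim T^{-1/2}.
\]

By reversibility, the covariance of $f$ at time lag $s$ is therefore $O(s^{-1/2})$. So $\int_0^\infty\mu e^{-\mu s}\mathbf j_{-s}^\epsilon\dd s$ has variance $O(\epsilon^{-2}\sqrt\mu)=O(\epsilon^2)$. Together with Step~2, this gives $\Var\mathbf q(b)\lesssim\epsilon^c$.\qed

\subsection{Proof of Proposition~\ref{p:micro}}

Take $\mu=\ell^{-c'}$ with $c'>0$ small. Then \eqref{e:m1} follows from Lemma~\ref{l:poly}.

By \eqref{e:key}, one derivative of $\Pi_\ell(F+\bar a\eta(\cdot,1))(0)$ is given, at the bond $b=(y,i)$, by
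\[
\zeta_\ell(y)\big(\bar a\,e_1(b)-\mu D_b\Phi\big)+\sum_x\big(\zeta_\ell(x)-\zeta_\ell(y)\big)D_bF(x).
\]
Interpolating between Lemmas~\ref{l:hom} and~\ref{l:poly}, the first bracket is $O(\mu^c)$ in $L^p$ for some $p>2$. By Lemma~\ref{l:poly}, the $L^p$ norms of the second term sum over $b$ to $O(\mu^{-C}/\ell)$. Replacing $\eta(\cdot,1)$ by $\omega_1$ changes the sensitivity by $O(1/\ell)$. This proves \eqref{e:m3}.

For \eqref{e:m2}, put $l=\log\ell$. The bound $\|\nabla_e\chi\|\lesssim l$ follows from \eqref{e:en} and Lemma~\ref{l:hom}. By H\"older's inequality and interpolation,
\begin{equation}\label{e:int}
\|GG'\|\lesssim\|G\|_l\,(1+\|G'\|)\qquad\text{whenever }\|G'\|_4\le\ell^C .
\end{equation}
By \eqref{e:conc} and \eqref{e:mom}, we also have $\|\Pi_\rho V'(\eta)\|_l\le l^C/\rho$. Write
\[
F=\cA x_1+\cA\Pi_L\chi+\cA\chi',\qquad\chi'=\chi-\Pi_L\chi .
\]
The first term is covered by the bound just stated.

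For the second term we use the first expression in \eqref{e:A}. After $\Pi_L$ is applied, $V'$ can be replaced there by $\Pi_{L/4}V'$. So \eqref{e:int} bounds that part by $l^C/L$. By Cauchy--Schwarz and \eqref{e:en}, $\|\cD\Pi_L\chi\|\lesssim|\zeta_L|_2\lesssim1/L$.

For the third term we use the second expression in \eqref{e:A}. With $f=\zeta_L\chi'$, two integrations by parts give
\[
\E\Big(\sum_xD_x^*f(x)\Big)^2=\E\sum_bV''(\eta(b))\nabla f(b)^2+\E\sum_{x,y}D_yf(x)D_xf(y)\le l^C/L^2 .
\]
Here we used \eqref{e:en}, \eqref{e:int} and $\|\chi'\|\lesssim lL$. Finally, $\chi'$ is the sum of $\chi^\rho=(\Pi_{\rho/2}-\Pi_\rho)\chi$ over the powers of two $1\le\rho\le L$, and $\|\chi^\rho\|\lesssim l\rho$. In $\Pi_L\nabla^*(V'\bar\chi^\rho)$ we can replace $V'$ by $\Pi_{\rho/6}V'$. So by \eqref{e:int} each of these $O(l)$ terms has norm at most $l^C/L$.\qed

\section{Proof of Theorem~\ref{t:approx}}\label{s:final}

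Apply Proposition~\ref{p:micro} with $\ell=\ell_0$, and set $\chi_i=F_i=0$ for $i\notin I$. Carry out the construction of Section~\ref{s:casc} with the resulting $\bar a$, and define
\[
U=U_0+\chi\cdot\partial U_0 .
\]
The data (a) give the function $U$ of the theorem, and the data (b) give $U^\xi$.

\medskip
\noindent\emph{Step 1: size and gradient.} Put $u'=\sum_kv_k\cdot z_k$ and $u''=\chi\cdot\partial U_0$. By \eqref{e:piece}, Lemma~\ref{l:rem} and \eqref{e:m1},
\[
\|u'\|_M\le M^{Cn}R_n\le\sqrt t/K,\qquad\|u''\|_8+\|\nabla_eU\|_8\le M^{Cn}\ell_0=t^{o(1)} .
\]
This proves \eqref{e:small} and the bound on $\|U^\xi\|$.

Every power of $\ell_0$ is negligible after division by $r_1$. Hence $\nabla_eU=(e+\nabla_e\chi)\cdot g_0$ up to an error that is negligible in $L^4$. By \eqref{e:m2} and \eqref{e:int}, $\|(1+c_e)(1+|\nabla_e\chi|)\|\le m^C$. So \eqref{e:fact} and \eqref{e:macro} give
\begin{equation}\label{e:grad}
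\|(1+c_{\pm e_i})\nabla_{\pm e_i}U\|^2\le m^C\cZ\quad(i\in I),\qquad
\|\nabla_{\pm e_i}U\mp g_0^{(i)}\|^2\le m^C\cZ\quad(i\notin I).
\end{equation}

\noindent\emph{Step 2: the antisymmetric part.} Expand the differences of $U_0$ and $\partial U_0$ in their Taylor series. This gives
\[
\cA U-\cA_0U_0=\Pi_{\ell_0}(F+\bar a\omega)\cdot\partial U_0+\chi\cdot\cD\partial U_0+\sum_{d\ge1}T_d\cdot\partial^{d+1}U_0+(1-\Pi_{\ell_0})F\cdot\partial U_0,
\]
where, with the sum over active $e$,
\[
T_d(x)=\frac12\sum_eV'\big(\phi(x)-\phi(x+e)\big)\Big(\frac e{(d+1)!}+\frac{\chi(x+e)}{d!}\Big)\otimes e^{\otimes d}.
\]
The field $T_d$ has parity $(-1)^{d+1}$. It is centred because it changes sign under the flip, and its components have sensitivity $O(\ell_0)$. The fields $\Pi_{\ell_0}(F+\bar a\omega)$ and $\chi$ are odd. So Lemma~\ref{l:rem}, \eqref{e:m1} and \eqref{e:m3} show that the first three terms are negligible in $\|\cdot\|_{-1}$.

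The last term is the sum of $(\Pi_{L/2}-\Pi_L)F\cdot\partial U_0$ over the powers of two $1\le L\le\ell_0$. Each summand has spectrum in $\{|k|\ge1/(4L)\}$. By \eqref{e:fact}, \eqref{e:m1} and \eqref{e:m2}, its $\|\cdot\|_{-1}$ norm is at most $m^C\|\sP g_0\|$ plus a negligible error. Together with \eqref{e:macro}, this gives
\begin{equation}\label{e:AU}
\|\cA U-\dv J_0+\mathrm i\xi e^{\mathrm i\xi x_1}\|_{-1}^2\le m^C\cZ .
\end{equation}

\noindent\emph{Step 3: conclusion.} In the isotropic case $\|\dv J_0\|_{-1}^2\lesssim\|J_0\|^2\le m^C\cZ$. So \eqref{e:grad} and \eqref{e:AU} prove (ii).

In the anisotropic case $m^C\cZ=o(M^{2/3})$. Take $q=g_0^{(2)}$. By \eqref{e:piece},
\[
[q]_2+[q^2]_2\le M^{Cn}R_n\le\sqrt t/M^2 .
\]
By \eqref{e:vert} and Lemma~\ref{l:nu}, $2\|q\|^2=(1+o(1))\varsigma^2M^{2/3}$. The bounds on the gradient in (i) are \eqref{e:grad}.

It remains to bound $\cL U$. By \eqref{e:grad}, and because $\nabla_{e_2}q+\nabla_{-e_2}q$ and $\nabla_{e_2}q-\partial_2q$ are divergences of negligible fields, we have $\|\cS U+\partial_2q\|_{-1}=o(M^{1/3})$. Hence \eqref{e:AU}, \eqref{e:macro} and \eqref{e:vert} yield
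\[
\|\cL U\|_{-1}\lesssim\|J_0^{(1)}\|+\|g_0^{(2)}+J_0^{(2)}\|+o(M^{1/3})=o(M^{1/3}).
\]
This proves (i).\qed

\end{document}
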